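\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title[Entropy of weak solutions of the Boltzmann equation]{Finiteness of entropy and uniqueness for the homogeneous Boltzmann equation with finite energy measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}

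\begin{document}

\begin{abstract}
We study the $3D$ spatially homogeneous Boltzmann equation without cutoff, with kinetic exponent $\gamma$ and angular singularity of order $\nu\in(0,2)$. The initial condition is any probability measure of finite energy other than a Dirac mass. If $0\le\gamma+\nu<2$, we show that every weak solution satisfies the $H$-theorem and has an entropy at most $(4/\nu)\log(1/t)+C$ for small $t>0$. The constant $4/\nu$ is optimal when $\gamma\ge0$. For moderately soft potentials, we deduce that the weak solution is unique and lies in a Besov space at all positive times. For very soft potentials, $-2<\gamma+\nu<0$, we build one solution obeying the same entropy bound.
\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{The Boltzmann equation}
In a dilute gas whose state does not depend on position, the velocity distribution $f_t$ obeys
\begin{equation}\label{be}
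\partial_tf_t(v)=\int_{\rr^3}\int_{\Sp}B(|v-v_*|,\cos\theta)\big[f_t(v')f_t(v_*')-f_t(v)f_t(v_*)\big]\,d\sigma\,dv_*.
\end{equation}
Here, with the notation $p=v+v_*$ and $z=v-v_*$ used throughout,
\[
v'=\frac{p+|z|\sigma}2,\qquad v'_*=\frac{p-|z|\sigma}2,
\]
and $(\theta,\varphi)$ are the spherical coordinates of $\sigma$ around the axis $z$. Formally, mass, momentum and energy are conserved and the entropy decreases. A general reference is Villani \cite{V02}.

\subsection{Assumptions}
We suppose that $\nu\in(0,2)$, that $|\gamma+\nu|<2$, and that
\begin{equation}\label{A}\tag{$A_{\gamma,\nu}$}
\begin{cases}
B(r,\cos\theta)\sin\theta=\alpha(r)b(\theta),\qquad \alpha(r)=r^\gamma,\\
c_0\theta^{-1-\nu}\le b(\theta)\le C_0\theta^{-1-\nu}\ \text{ on }(0,\pi/2],\qquad b=0\ \text{ on }(\pi/2,\pi],
\end{cases}
\end{equation}
for a measurable $b$ and some $0<c_0\le C_0$. We write $d\beta=b(\theta)\,d\theta\,d\varphi$. A repulsive force in $1/r^n$, with $n>2$, leads after the usual symmetrization to $\gamma=(n-5)/(n-1)$ and $\nu=2/(n-1)$. All these forces are covered, and $\gamma+\nu\ge0$ corresponds to $n\ge3$.

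\subsection{Functional spaces}
We use the following objects.
\begin{itemize}
\item $\cP_2$ is the set of probability measures $f$ on $\rr^3$ with $m_2(f):=\int|v|^2f(dv)<\infty$, and $W_2$ is the quadratic Wasserstein distance.
\item $q(f,r):=\sup_wf(\bar B(w,r))$ is the concentration function. Thus $q(f,0)$ is the mass of the largest atom of $f$.
\item $H(f):=\int f\log f$ if $f\in\cP_2$ has a density, and $H(f):=\infty$ otherwise. On sets where $m_2$ is bounded, $H$ is bounded below and weakly lower semicontinuous.
\item For a density $u$ and a weight $\omega\ge0$, with the usual shorthand $u'=u(v')$, etc.,
\[
D_\omega(u):=\frac14\iiint\omega(|z|)\,(u'u_*'-uu_*)\log\frac{u'u_*'}{uu_*}\,d\beta\,dv\,dv_*.
\]
The entropy dissipation is $D:=D_\alpha$.
\item For $s\in(0,1)$, $B^s_{1,\infty}$ is the set of $f\in L^1(\rr^3)$ with $\sup_{0<|h|<1}|h|^{-s}\|f(\cdot+h)-f\|_{L^1}<\infty$.
\end{itemize}

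\subsection{Weak solutions}
For $\phi\in C^2(\rr^3)$ we set $\cA\phi(v,v)=0$ and, if $v\ne v_*$,
\[
\cA\phi(v,v_*):=\frac{\alpha(|z|)}2\int_0^{\pi/2}\Big(\int_0^{2\pi}\big[\phi(v')+\phi(v_*')-\phi(v)-\phi(v_*)\big]d\varphi\Big)b(\theta)\,d\theta.
\]

\begin{defi}\label{dfws}
A measurable family $(f_t)_{t\ge0}\subset\cP_2$ is a weak solution to \eqref{be} if its momentum and energy are constant and if, for all $t\ge0$ and all $\phi\in C^2_b(\rr^3)$,
\begin{equation}\label{wbe}
\int\phi\,df_t=\int\phi\,df_0+\int_0^t\iint\cA\phi(v,v_*)f_\tau(dv)f_\tau(dv_*)\,d\tau.
\end{equation}
When $\gamma<-2$, we also require that $\int_0^t\iint_{0<|z|<1}|z|^{\gamma+2}f_\tau(dv)f_\tau(dv_*)\,d\tau<\infty$.
\end{defi}

The integrals in \eqref{wbe} converge by \eqref{Abound} below. No entropy condition is part of the definition, and the weak solutions of \cite{F} are weak solutions in this sense. Existence for any $f_0\in\cP_2$ is due to Lu and Mouhot \cite{LM} when $\gamma>0$. See Morimoto, Wang and Yang \cite{MWY} for $\gamma\ge-2$.

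\subsection{Main result}

\begin{theorem}\label{mr}
Assume \eqref{A} with $\nu\in(0,2)$ and $|\gamma+\nu|<2$. Let $f_0\in\cP_2$ be different from a Dirac mass. There is a constant $C$, depending only on $f_0,\gamma,\nu,c_0,C_0$, such that the following holds.

\emph{(i)} If $\gamma+\nu\ge0$, every weak solution starting from $f_0$ satisfies
\begin{gather}
H(f_t)\le\frac4\nu\log_+\frac1t+C\qquad\text{for all }t>0,\label{Hbound}\\
H(f_{t_1})+\int_{t_0}^{t_1}D(f_t)\,dt\le H(f_{t_0})\qquad\text{for all }0\le t_0\le t_1.\label{Hthm}
\end{gather}

\emph{(ii)} If $-\nu<\gamma\le0$, there is exactly one weak solution starting from $f_0$. For all $t>0$, it satisfies $f_t\in B^s_{1,\infty}$ with $s=\nu/(2+|\gamma|)$.

\emph{(iii)} If $\gamma+\nu<0$, there is a weak solution starting from $f_0$ which satisfies \eqref{Hbound}.
\end{theorem}

Dirac masses are stationary, so they have to be excluded. The next result shows that the logarithm in \eqref{Hbound} is the right order when $\gamma+\nu\ge0$, and that $4/\nu$ is the best constant when $\gamma\ge0$.

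\begin{prop}\label{opt}
Assume \eqref{A} with $0\le\gamma+\nu<2$. Let $f_0=(\delta_e+\delta_{-e})/2$ with $|e|=1$. Every weak solution starting from $f_0$ satisfies
\[
\liminf_{t\to0}\frac{H(f_t)}{\log(1/t)}\ge\frac4\nu+\frac{\min(\gamma,0)}{\nu^2}\ge\frac3\nu.
\]
\end{prop}

We leave three questions open. When $\gamma+\nu<0$, we do not prove that \emph{every} weak solution has a finite entropy. We do not prove uniqueness when $\gamma+\nu\le0$ or $\gamma>0$. And we do not identify the best constant in \eqref{Hbound} when $\gamma<0$.

\subsection{Known regularization results}
\begin{itemize}
\item The closest work is that of Fournier \cite{F}, who treats $\gamma\in(-1,1)$ and $\nu\in(0,1)$ with $\gamma+\nu>0$. For $\gamma>0$, he obtains Besov regularity, hence a finite entropy, for any solution having all its moments at positive times. For $\gamma\le0$, he obtains the same for one particular solution, provided $f_0$ has a moment of order $4+\gamma+4|\gamma|/\nu$.

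\item Morimoto and Yang \cite{MY} prove full smoothing of measure data when $\gamma=0$. Morimoto, Wang and Yang \cite{MWY} build a solution in the Schwartz class when $\max(-\nu,-1)<\gamma\le2$ and $\theta^{1+\nu}b(\theta)$ has a limit at $0$. For $\gamma<0$ they need $f_0$ to have moments of all orders. See Tu and Wang \cite{TW} for the Debye--Yukawa potential.

\item For very soft potentials, the results we know of start from a finite entropy \cite{V98,ADVW,CS}, from a bounded function \cite{ISV}, or from a Sobolev space contained in $H^{-1}_{\rm loc}$ \cite{DGJ}. None of them allows atoms.
\end{itemize}
As far as we know, Theorem \ref{mr} is the first result of this kind for soft potentials which needs no moment beyond the energy, the first which applies to all weak solutions, and the first for general measure data when $\gamma+\nu\le0$ or $\gamma\le-1$.

The Besov exponents of \cite{F} are at most $(\sqrt2-1)^2/2<0.086$. The exponent in (ii) is larger as soon as $\nu\ge1/5$, and it is at least $1/4$ for the forces $1/r^n$ with $3<n\le5$. By uniqueness, the regularity found in \cite{F} and \cite{MWY} for $\gamma\le0$ now holds for the only solution, under the assumptions of these papers. Point (i) also makes the smoothing theorems for finite entropy solutions, such as those of \cite{AMUXY}, available for all weak solutions with enough moments.

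\subsection{Known uniqueness results}
Measure data are allowed when $\gamma=0$ (Toscani and Villani \cite{TV}), and when $\gamma>0$ and $\nu<1$ under an exponential moment condition (Fournier and Mouhot \cite{FMo}). For $\gamma<0$, the known results \cite{FMo,FG,Xu,FMi,DGJ} assume some integrability or regularity of $f_0$, and the case of measures is mentioned as open in \cite[Remark 1.3]{MWY}. We will settle it for $\gamma>-\nu$ by checking that all weak solutions meet the criterion of Fournier and Gu\'erin \cite{FG}.

\subsection{Comments on the method}
We follow the entropy of $f_t$ convolved with a Gaussian of width $\delta$. When $\gamma=0$, Gaussian convolution commutes with collisions, as observed by Bobylev \cite{Bob}. Erbar \cite{Er} used this fact, together with an added lower bound, to prove a chain rule for the entropy in the cutoff case. When $\gamma\ne0$ a commutator appears, somewhat as in DiPerna and Lions \cite{DL}. Our main lemma shows that, up to a small part of the dissipation, it is carried by the pairs of particles at distance of order $\delta$.

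We then need lower bounds for the dissipation. Those of Alexandre, Desvillettes, Villani and Wennberg \cite{ADVW} and of Chaker and Silvestre \cite{CS} have constants which depend on the entropy, and they degenerate for measures close to a line. This difficulty is bypassed in \cite{MY,F,MWY} by letting the solution spread first. We start from the cancellation idea of \cite{ADVW}, but use the curvature of the collision sphere to get constants which only require some distance from Dirac masses.

The Besov estimate is a nonlinear interpolation, in the spirit of Tartar \cite{T}. We interpolate between the stability estimate of \cite{FG} and the decay of the Fisher information discovered by Imbert, Silvestre and Villani \cite{ISV}.

\subsection{Heuristics}
A grazing collision of angle $\theta$ moves a particle by about $\theta$ in the two directions orthogonal to $z$, and by about $\theta^2$ along $z$. During a time $t$, the typical angle is $t^{1/\nu}$. So even in the worst geometry, an atom is spread over a volume $t^{1/\nu}\cdot t^{1/\nu}\cdot t^{2/\nu}$. This explains the constant $4/\nu$.

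Next, a cluster of size $\delta$ is dispersed by the rest of the gas at rate $\delta^{-\nu}$, while its internal collisions, which cause the commutator, occur at rate $\delta^\gamma$. This explains the threshold $\gamma+\nu=0$.

\subsection{Plan of the paper}
Section \ref{sws} gathers elementary facts on weak solutions. The commutator is estimated in Section \ref{sml} and the dissipation in Section \ref{slb}. We combine them in Section \ref{sap}, and prove point (i) and uniqueness in Section \ref{scon}. The last three sections deal with Besov regularity, with Proposition \ref{opt} and with point (iii).

\subsection{Notation}
We set $\jp v=(1+|v|^2)^{1/2}$, $x_\pm=\max(\pm x,0)$ and $G_\delta(v)=(\pi\delta^2)^{-3/2}e^{-|v|^2/\delta^2}$. Positive constants $C$ and $c$ depend only on $\gamma,\nu,c_0,C_0$ and on their subscripts, unless stated otherwise. Note that $-4<\gamma<2$.

\section{Weak solutions}\label{sws}

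To prepare for point (iii), we allow $\alpha(r)=(r^2+\kappa^2)^{\gamma/2}$, and we define $\cA$, $D$ and weak solutions accordingly. We call $\alpha$ \emph{admissible} if
\[
\text{either}\quad\kappa=0\text{ and }\gamma+\nu\ge0,\qquad\text{or}\quad\kappa\in(0,1]\text{ and }\gamma+\nu<0.
\]
We call the case $\gamma+\nu=0$ \emph{critical}. Put $\delta_0=1/2$ if $\kappa=0$ and $\delta_0=\kappa/2$ otherwise. An admissible $\alpha$ satisfies $\alpha(r)\le r^\gamma$ and
\begin{equation}\label{alpha}
\Big|\log\frac{\alpha(r)}{\alpha(r')}\Big|\le4\Big|\log\frac r{r'}\Big|,\qquad\quad\alpha(r)\le4\alpha(\delta)(\delta/r)^\nu\quad\text{if }0<r\le\delta\le\delta_0.
\end{equation}
We will often use that, for all $\rho>0$,
\begin{equation}\label{ang}
\int_0^{\pi/2}\min(1,\theta^2\rho^2)\,b(\theta)\,d\theta\le C\min(\rho^2,\rho^\nu).
\end{equation}

\begin{lem}\label{taylor}
Let $E$ be a Banach space, $x_0\in\rr^d$, $L:\rr^3\to\rr^d$ a linear map and $\chi\in C^2(\rr^d,E)$. Let $K_0$ and $K_2$ bound $|\chi|$ and $|D^2\chi|$ on $\bar B(x_0,|L|)$. Set $h(\sigma)=\chi(x_0+L\sigma)+\chi(x_0-L\sigma)$. In spherical coordinates around any $\sigma_0\in\Sp$,
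\[
\int_0^{\pi/2}\Big|\int_0^{2\pi}[h(\sigma)-h(\sigma_0)]\,d\varphi\Big|\,b(\theta)\,d\theta\le C\min\big\{K_2|L|^2,\,(K_0+K_2)|L|^\nu\big\}.
\]
\end{lem}

\begin{proof}
On the unit ball, $h$ is even and $|D^2h|\le2K_2|L|^2$, whence $|Dh|\le2K_2|L|^2$. Moreover $|\sigma-\sigma_0|\le\theta$ and $\int(\sigma-\sigma_0)d\varphi=-2\pi(1-\cos\theta)\sigma_0$. By Taylor's formula, the inner integral has norm at most $C\min(K_0,K_2\theta^2|L|^2)$. It remains to use \eqref{ang}.
\end{proof}

In particular, if $K_0$ and $K_2$ bound $|\phi|$ and $|D^2\phi|$ on the ball with diameter $[v,v_*]$,
\begin{equation}\label{Abound}
|\cA\phi(v,v_*)|\le C\alpha(|z|)\min\big\{K_2|z|^2,\,(K_0+K_2)|z|^\nu\big\}.
\end{equation}
This bound also holds with an angular cutoff. By dominated convergence, $\cA\phi$ is continuous outside the diagonal.

For $\lambda\in(0,1)$, we measure the distance to Dirac masses through the sets
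\[
\cS_\lambda:=\{f\in\cP_2:\ m_2(f)\le1/\lambda,\ q(f,\lambda)\le1-\lambda\}.
\]

\begin{lem}\label{spread}
Let $f_0\in\cP_2$ be different from a Dirac mass.

\emph{(i)} There are $\lambda>0$ and $\phi_1,\phi_2\in C^2_c$ with $\int\phi_i\,df_0\ge2\lambda$, such that any $f\in\cP_2$ with $m_2(f)=m_2(f_0)$ and $\min_i\int\phi_i\,df\ge\lambda$ belongs to $\cS_\lambda$.

\emph{(ii)} A weak solution starting from $f_0$ is continuous for $W_2$. For each $T>0$, there is $\lambda>0$ such that $f_t\in\cS_\lambda$ for all $t\in[0,T]$.

\emph{(iii)} A subset of $\cP_2$ on which $H$ and $m_2$ are bounded is contained in some $\cS_\lambda$.
\end{lem}

\begin{proof}
For (i), take bump functions $0\le\phi_i\le1$ around two points of the support of $f_0$, with disjoint supports. If $\lambda$ is small, any ball of radius $\lambda$ misses one of the two supports.

For (ii), \eqref{wbe} gives weak continuity, and the energy is constant, whence continuity for $W_2$. The variance is constant, so no $f_t$ is a Dirac mass. We conclude by (i) and the compactness of $[0,T]$.

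Point (iii) holds because such a set is uniformly integrable.
\end{proof}

For $k\ge1$, let $B_k$ be the bounded cross section obtained by replacing $\kappa$ by $\kappa\vee k^{-1}$ and $b$ by $b\ind_{\{\theta>1/k\}}$, where $\gamma\le0$. Classically, the corresponding equation has a unique solution $f^k$ starting from $f_0\in\cP_2$, and it conserves momentum and energy.

\begin{lem}\label{exist}
If $\alpha$ is admissible and $\gamma\le0$, a subsequence of $f^k$ converges, weakly at each time, to a weak solution starting from $f_0$.
\end{lem}

\begin{proof}
Let $\phi\in C_b^2$. By \eqref{Abound}, the functions $\cA_k\phi$ associated with $B_k$ are continuous, are bounded by $C_{\phi,\kappa}\jp z^{(\gamma+\nu)_+}$, and tend to $\cA\phi$ locally uniformly. Here we use that $\gamma>-2$ if $\kappa=0$. Since the energy is bounded, the sequence is tight and equicontinuous in time. Since $(\gamma+\nu)_+<2$, any limit satisfies \eqref{wbe}. It also conserves momentum, and $m_2(f_t)\le m_2(f_0)$.

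Finally, take $\phi_R(v)=|v|^2\chi(v/R)$, where $\chi\in C_c^2$ equals $1$ near $0$. Then $|\cA\phi_R|\le C_\chi\alpha(|z|)|z|^2$, which is integrable since $\gamma\le0$, and $\cA\phi_R\to0$ pointwise as $R\to\infty$. So the energy is conserved.
\end{proof}

\section{Main lemma}\label{sml}

We set $\zeta=2-(\gamma+\nu)_+>0$, $\alpha^\delta(r)=\alpha(r\vee\delta)$ and
\[
e_\delta(r)=\alpha^\delta(r)\min(r/\delta,\delta/r)^{2-\nu},\qquad\cR_\delta(f)=\iint e_\delta(|z|)\,f(dv)f(dv_*).
\]

\begin{lem}\label{main}
Let $\alpha$ be admissible, $\delta\in(0,\delta_0]$ and $f\in\cP_2$. Put $u=f\star G_\delta$ and $\phi=G_\delta\star\log u$, and assume that $\inf_v\jp v^6u(v)>0$. Then for all $\eta\in(0,1)$,
\[
\iint\cA\phi(v,v_*)f(dv)f(dv_*)\le-(1-\eta)D_{\alpha^\delta}(u)+C_\eta\cR_\delta(f).
\]
\end{lem}

The proof rests on an elementary inequality, whose right-hand side does not involve $\ell$.

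\begin{lem}\label{elem}
Let $\psi(x)=e^x-1-x$. For $M,M'>0$ and $N,\ell\in\rr$, with $\tau=|\log(M/M')|$,
\[
N(M-M')\ell-M\psi(\ell)-M'\psi(-\ell)\le2N^2\max(M,M')\big[\min(1,\tau^2)+\tau^2\ind_{\{|N|>1/2\}}\big].
\]
\end{lem}

\begin{proof}
By symmetry we may assume $M\ge M'$. Then $M-M'\le M\min(1,\tau)$. Call $\Delta$ the left-hand side.

Suppose $|N|\le1/2$. We use that $\psi(\ell)\ge\ell^2/(2+|\ell|)$. If $|\ell|\ge2$, this gives $\Delta\le0$. If $|\ell|\le2$, it gives $\Delta\le M(|N|\min(1,\tau)|\ell|-\ell^2/4)\le N^2M\min(1,\tau^2)$.

Suppose $|N|>1/2$. If $\ell\ge0$, then $\psi(\ell)\ge\ell^2/2$ and $\Delta\le N^2M\tau^2/2$. If $\ell=-x<0$, then $\Delta\le|N|(M-M')x-M'\psi(x)$. This function of $x$ is nonincreasing for $x\ge2|N|\tau$, because there, by convexity,
\[
M'(e^x-1)\ge2|N|M'(e^\tau-1)=2|N|(M-M').
\]
Hence $\Delta\le2N^2(M-M')\tau\le2N^2M\tau^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{main}]
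Since $|\log u|$ grows at most logarithmically, $|\phi|+|D^2\phi|$ is bounded by a multiple of $\jp v^\zeta$. By \eqref{Abound}, $|\cA\phi|$ is bounded by a multiple of $\jp v^2+\jp{v_*}^2$, uniformly with respect to an angular cutoff. By dominated and monotone convergence, it is enough to treat the case where $b$ is replaced by $b\ind_{\{\theta>\theta_0\}}$, with a constant independent of $\theta_0>0$. All the integrals below then converge absolutely.

\step{Step 1: commutation.} We write $X=(v,v_*)$, $Y=(w,w_*)$ and $y=w-w_*$. We denote by $X'$ and $Y'$ the post-collisional pairs, and $y'=|y|\sigma$. Let
\[
M(X,Y)=\tfrac12\big[G_\delta(w-v)G_\delta(w_*-v_*)+G_\delta(w-v_*)G_\delta(w_*-v)\big],\qquad U(Y)=u(w)u(w_*).
\]
Then
\[
U(Y)=\iint M(X,Y)f(dv)f(dv_*),\qquad\phi(v)+\phi(v_*)=\int M(X,Y)\log U(Y)\,dY.
\]
Observe that $M(X,Y)$ is the product of $\cosh(y\cdot z/\delta^2)$ by a function of $v+v_*$, $w+w_*$, $|z|$ and $|y|$, which are collision invariants. Applying to $\sigma$ a reflection which exchanges $y/|y|$ and $z/|z|$, we get Bobylev's identity
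\[
\int M(X',Y)\,d\beta=\int M(X,Y')\,d\beta,
\]
where $\theta$ is measured from $z$ on the left and from $y$ on the right. Write $M=M(X,Y)$, $M'=M(X,Y')$, $U'=U(Y')$ and $\ell=\log(U'/U)$. The measure $d\beta\,dY$ is symmetric under $Y\leftrightarrow Y'$, so that
\[
\cA\phi(X)=\frac{\alpha(|z|)}2\iint(M'-M)\log U\,d\beta\,dY=-\frac{\alpha(|z|)}4\iint(M'-M)\ell\,d\beta\,dY.
\]

\step{Step 2: splitting.} Put
\[
\bar\alpha=\alpha^\delta(|y|),\qquad N=\frac1\eta\Big(\frac{\alpha(|z|)}{\bar\alpha}-1\Big),\qquad\Psi=M\psi(\ell)+M'\psi(-\ell).
\]
If $z=0$, then $M=M'$, and we take $N=0$ and read the next left-hand side as $0$. We have
\[
-\alpha(|z|)(M'-M)\ell=-\bar\alpha\big[(M'-M)\ell-\eta\Psi\big]+\eta\bar\alpha\big[N(M-M')\ell-\Psi\big].
\]
Neither $\bar\alpha$ nor $\ell$ depends on $X$. Integrating against $f(dv)f(dv_*)$ turns $(M'-M)\ell$ into $(U'-U)\ell$, and turns $\Psi$ into $U\psi(\ell)+U'\psi(-\ell)=(U'-U)\ell$. So the first term contributes exactly $-(1-\eta)D_{\alpha^\delta}(u)$.

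We bound the second term by Lemma \ref{elem}, with
\[
\tau=\big|\log\cosh(y'\cdot z/\delta^2)-\log\cosh(y\cdot z/\delta^2)\big|.
\]
The quantities $\bar\alpha,N,\tau$ are invariant under $Y\leftrightarrow Y'$ and under $(y,y')\to(-y,-y')$. The first invariance allows us to replace $\max(M,M')$ by $2M$. Under the probability measure $M\,dY$, the law of $y$ is the symmetrized law of $z+\delta\xi$, with $\xi$ a standard Gaussian vector. Thus it only remains to show that, for $z\ne0$ and $y=z+\delta\xi$,
\begin{equation}\label{goal}
\E\Big[\bar\alpha N^2\int\big(\min(1,\tau^2)+\tau^2\min(1,N^4)\big)\,d\beta\Big]\le C_\eta e_\delta(|z|).
\end{equation}
We set $\rho=|z|/\delta$ and $\Xi=2+|\xi|$. All the moments of $\Xi$ are finite.

\step{Step 3: the case $\rho\ge1$.} Here $|y|\le\Xi|z|$. We have
\[
(y'-y)\cdot z=-(1-\cos\theta)|y|^2-\delta(y'-y)\cdot\xi\qquad\text{and}\qquad|y'-y|\le\theta|y|.
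\]
Since $\log\cosh$ is $1$-Lipschitz, $\tau\le\Xi^2(\theta^2\rho^2+\theta\rho)$. By \eqref{ang},
\[
\int\min(1,\tau^2)\,d\beta\le C\Xi^4\rho^\nu,\qquad\int\tau^2\,d\beta\le C\Xi^4\rho^4.
\]
The ratio $(|y|\vee\delta)/|z|$ lies in $[1/\Xi,\Xi]$, and its distance to $1$ is at most $\Xi/\rho$. By \eqref{alpha}, $\bar\alpha\le\Xi^4\alpha(|z|)$ and $|N|\le C_\eta\Xi^6/\rho$. So the left-hand side of \eqref{goal} is at most $C_\eta\alpha(|z|)\rho^{-2}(\rho^\nu+1)\le C_\eta e_\delta(|z|)$.

\step{Step 4: the case $\rho<1$.} Now $|y|\le\Xi\delta$. Since $|(\log\cosh)'(x)|\le|x|$, we get $\tau\le\Xi^2\theta\rho^2$, whence $\int\tau^2d\beta\le C\Xi^4\rho^4$. By \eqref{alpha}, $\bar\alpha/\alpha(\delta)\in[\Xi^{-4},\Xi^4]$ and
\[
\bar\alpha N^2\le C_\eta\big(\alpha(|z|)^2/\bar\alpha+\bar\alpha\big)\le C_\eta\Xi^4\alpha(\delta)\rho^{-2\nu}.
\]
So the left-hand side of \eqref{goal} is at most $C_\eta\alpha(\delta)\rho^{4-2\nu}\le C_\eta e_\delta(|z|)$.
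\end{proof}

\section{Lower bounds for the dissipation}\label{slb}

We use the reference weight $a(r)=r^\gamma$ if $\gamma>0$ and $a(r)=\frac14(r\vee1)^\gamma$ if $\gamma\le0$. For any admissible $\alpha$ and $\delta\le1$, we have $a\le\alpha$ and $a\le\alpha^\delta$.

Given a density $u\in\cP_2$ and a point $v_*$, we pass to logarithmic polar coordinates around $v_*$ and define, on the cylinder $\rr\times\Sp$,
\[
g_{v_*}(x,\omega)=\big[a(e^x)e^{3x}u(v_*+e^x\omega)\big]^{1/2}.
\]
Thus $g_{v_*}^2\,dx\,d\omega=a(|z|)u(v)\,dv$, and $\|g_{v_*}\|_{L^2}^2\le C(1+m_2(u)+|v_*|^2)$. For $g\in L^2(\rr\times\Sp)$, let $\hat g_l(k)$ be the Fourier transform in $x$ of its projection on the spherical harmonics of degree $l$. We set
\[
\cN(g)=\sum_{l\ge0}\int_\rr\big(1+l+|k|^{1/2}\big)^\nu\|\hat g_l(k)\|^2_{L^2(\Sp)}\,dk.
\]

\begin{lem}\label{cyl}
For any density $u\in\cP_2$, we have $\int\cN(g_{v_*})u(v_*)\,dv_*\le C\big(1+m_2(u)+D_a(u)\big)$.
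\end{lem}

\begin{proof}
\emph{Step 1.} We have $v'-v_*=|z|\cos(\theta/2)\,\omega'$, where $\omega'$ makes an angle $\theta/2$ with $\omega=z/|z|$ and has azimuth $\varphi$. In the cylinder, $v'$ therefore has coordinates $(x+x_\theta,\omega')$, where
\[
x_\theta=\log\cos(\theta/2),\qquad\theta^2/8\le|x_\theta|\le\theta^2/4.
\]
Write $g=g_{v_*}$, $g'=g(x+x_\theta,\omega')$ and $T_\theta g=\frac1{2\pi}\int g'\,d\varphi$. The operator $T_\theta$ preserves integrals. By the Funk--Hecke formula, it multiplies $\hat g_l(k)$ by $e^{ikx_\theta}P_l(\cos(\theta/2))$, where $P_l$ is the Legendre polynomial.

\step{Step 2.} For $\theta_0>0$, the symmetries $(v,v_*)\leftrightarrow(v',v_*')$ and $v\leftrightarrow v_*$ give
\[
D_a(u)\ge\iiint_{\theta>\theta_0}a(|z|)\,uu_*\log\frac u{u'}\,d\beta\,dv\,dv_*.
\]
Splitting the logarithm is legitimate, since $uu_*\log_+(u'/u)\le u'u_*$, which is integrable here by Step 1. Next, $x\mapsto\log(a(e^x)e^{3x})$ is $7$-Lipschitz, so that
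\[
\log\frac u{u'}\ge2\log\frac g{g'}-7|x_\theta|\ge2\Big(1-\frac{g'}g\Big)-2\theta^2.
\]
For fixed $v_*$ and $\theta$, this yields
\[
\iint a(|z|)\,u\log\frac u{u'}\,d\varphi\,dv\ge4\pi\langle g,g-T_\theta g\rangle_{L^2}-4\pi\theta^2\|g\|_{L^2}^2.
\]
We integrate against $b(\theta)d\theta\,u(v_*)dv_*$, use Plancherel's identity and let $\theta_0\to0$. We see that it suffices to prove that $1+\Phi(k,l)\ge c(1+l+|k|^{1/2})^\nu$, where
\[
\Phi(k,l)=\int_0^{\pi/2}\big[1-\cos(kx_\theta)P_l(\cos(\theta/2))\big]\,b(\theta)\,d\theta.
\]

\step{Step 3.} The bracket is nonnegative, as $|P_l|\le1$. Bernstein's inequality \cite[Theorem 7.3.3]{Sz} states that $|P_l(\cos\vartheta)|\le(2/(\pi l\sin\vartheta))^{1/2}$. For $l\ge16$, the bracket is thus at least $1/2$ on $[8/l,16/l]$, whence $\Phi\ge cl^\nu$. For $|k|\ge4$ and $\theta\in[|k|^{-1/2},2|k|^{-1/2}]$, we have $|kx_\theta|\in[1/8,1]$, whence $\Phi\ge c|k|^{\nu/2}$.
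\end{proof}

\begin{prop}\label{coer}
Let $u\in\cS_\lambda$ be a density and $K=1+D_a(u)$. Then:

\emph{(i)} $H(u)\le\frac4\nu\log K+C_\lambda$;

\emph{(ii)} for all $w\in\rr^3$ and $r\in(0,2]$, $u(\bar B(w,r))\le C_\lambda Kr^\nu\jp w^{(\gamma+\nu)_-}$;

\emph{(iii)} if $\gamma+\nu\ge0$, then for all $f\in\cP_2$ and $r>0$,
\[
\int f(\bar B(v,r))\,u(v)\,dv\le C_\lambda Kr^\nu q(f,r)^{1-\nu/2}.
\]
\end{prop}

\begin{proof}
For each $v$, the set $A_v=\{v_*:|v_*|\le2/\lambda,\ |v-v_*|>\lambda\}$ satisfies $u(A_v)\ge\lambda/2$. For $v_*\in A_v$, $|z|$ is comparable to $\jp v$ and $a(|z|)$ to $\jp v^\gamma$, with constants depending on $\lambda$.

\step{Point (i).} Fix $|v_*|\le2/\lambda$ and $g=g_{v_*}$, so that $\|g\|_{L^2}\le C_\lambda$. For $L\ge1$, let $\Pi g$ retain the frequencies $l\le L$ and $|k|\le L^2$. By the Cauchy--Schwarz inequality and the addition theorem for spherical harmonics,
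\[
\|\Pi g\|_{L^\infty}\le CL^2\|g\|_{L^2}\le C_\lambda L^2,\qquad\text{while}\qquad\|g-\Pi g\|^2_{L^2}\le L^{-\nu}\cN(g).
\]
Where $g>2\|\Pi g\|_{L^\infty}$, we have $g\le2|g-\Pi g|$. Hence for all $\Lambda>0$,
\[
\int_{\{g^2>\Lambda\}}g^2\le C_\lambda\Lambda^{-\nu/4}\cN(g).
\]
(For $\Lambda\le C_\lambda$, simply use $\|g\|^2_{L^2}\le\cN(g)$.)

Let $E_\Lambda=\{v:u(v)>\Lambda\jp v\}$. If $v\in E_\Lambda$ and $v_*\in A_v$, then $g_{v_*}^2>c_\lambda\Lambda$ at the point $v$, because $\gamma+3\ge-1$. We integrate the last display against $u(v_*)dv_*$ and use Lemma \ref{cyl}. This gives $\int_{E_\Lambda}\jp v^{-4}u\le C_\lambda K\Lambda^{-\nu/4}$. By H\"older's inequality,
\[
u(E_\Lambda)\le\Big(\int_{E_\Lambda}\jp v^{-4}u\Big)^{1/3}\Big(\int\jp v^2u\Big)^{2/3}\le C_\lambda\big(K\Lambda^{-\nu/4}\big)^{1/3}.
\]
Finally, using this bound for $\Lambda\ge K^{4/\nu}$ and $u(E_\Lambda)\le1$ otherwise,
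\[
H(u)\le\int u\log\jp v+\int_1^\infty u(E_\Lambda)\frac{d\Lambda}\Lambda\le\frac4\nu\log K+C_\lambda.
\]

\step{Points (ii) and (iii).} Let $W(v)=f(\bar B(v,r))$, which we view on the sphere $\omega\mapsto v_*+e^x\omega$. It is bounded by $q(f,r)$. Its integral in $\omega$ is at most $C(re^{-x})^2$, because a ball of radius $r$ cuts out a set of directions of diameter at most $2re^{-x}$. Thus
\[
\|W\|_{L^{2/\nu}(\Sp)}\le Cq(f,r)^{1-\nu/2}r^\nu e^{-\nu x}.
\]
By H\"older's inequality and the embedding $H^{\nu/2}(\Sp)\subset L^{4/(2-\nu)}(\Sp)$,
\[
\int a(|z|)|z|^\nu W(v)u(v)\,dv=\iint e^{\nu x}Wg_{v_*}^2\,d\omega\,dx\le Cq(f,r)^{1-\nu/2}r^\nu\cN(g_{v_*}).
\]
Integrating against $u(v_*)dv_*$, we find
\[
\int\jp v^{\gamma+\nu}W(v)u(v)\,dv\le C_\lambda Kr^\nu q(f,r)^{1-\nu/2}.
\]
This implies (iii), and also (ii) if we take for $f$ the Dirac mass at $w$.
\end{proof}

\section{Approximation}\label{sap}

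In this section, $\alpha$ is admissible and $(f_t)_{t\ge0}$ is a weak solution. Let $\mu$ be the probability density proportional to $\jp v^{-6}$. For $\delta\in(0,\delta_0]$, and for some $\e\in(0,\delta]$ to be chosen, we set
\[
f_t^\delta=(1-\e)f_t+\e\mu,\qquad u_t^\delta=f^\delta_t\star G_\delta.
\]

\begin{lem}\label{diff}
One can choose $\e$ so that $t\mapsto H(u^\delta_t)$ is locally absolutely continuous and, for all $\eta\in(0,1)$ and a.e.\ $t$,
\begin{equation}\label{dH}
\frac d{dt}H(u^\delta_t)\le-(1-\eta)D_{\alpha^\delta}(u^\delta_t)+C_\eta\cR_\delta(f^\delta_t)+\delta.
\end{equation}
\end{lem}

\begin{proof}
Here $C_\delta$ may also depend on $\kappa$ and $m_2(f_0)$, but not on $\e$. Since $c\,\e\jp w^{-6}\le u^\delta_t(w)\le C\delta^{-3}$, we have $|\log u^\delta_t(w)|\le C_\delta\log(1/\e)\jp w^\zeta$. By \eqref{wbe},
\[
\partial_tu^\delta_t(w)=(1-\e)\iint\cA[G_\delta(w-\cdot)](v,v_*)\,f_t(dv)f_t(dv_*).
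\]
Lemma \ref{taylor}, applied with $E=L^1(\jp w^\zeta dw)$ and $\chi(v)=G_\delta(\cdot-v)$, shows that
\[
\int\big|\cA[G_\delta(w-\cdot)](v,v_*)\big|\jp w^\zeta\,dw\le C_\delta\big(\jp v^2+\jp{v_*}^2\big).
\]
So we may differentiate $u^\delta_t(w)\log u^\delta_t(w)$ in $t$ and use Fubini's theorem. With $\phi_t=G_\delta\star\log u^\delta_t$, we obtain
\[
\frac d{dt}H(u^\delta_t)=(1-\e)\iint\cA\phi_t\,df_t\,df_t,\qquad|\cA\phi_t|\le C_\delta\log(1/\e)\big(\jp v^2+\jp{v_*}^2\big).
\]
Replacing $(1-\e)f_t\otimes f_t$ by $f^\delta_t\otimes f^\delta_t$ costs at most $C_\delta\,\e\log(1/\e)$, which is less than $\delta$ for $\e$ small. We conclude by Lemma \ref{main}.
\end{proof}

We next absorb the remainder into the dissipation.

\begin{lem}\label{local}
Suppose that $f_t\in\cS_\lambda$ for all $t\in I=[t_0,t_1]$. Put $\bar q=\sup_Iq(f_t,0)$ in the critical case and $\bar q=0$ otherwise. There is $\e_\lambda>0$ such that:

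\emph{(i)} if $\bar q\le\e_\lambda$, then $H(f_t)\le\frac4\nu\log_+\frac1{t-t_0}+C_\lambda$ for all $t\in(t_0,t_1]$;

\emph{(ii)} if $\bar q=0$, then \eqref{Hthm} holds.
\end{lem}

\begin{proof}
Convolution does not increase the concentration function. So for $\delta$ small, $u^\delta_t\in\cS_{\lambda/2}$ for all $t\in I$. We write $K_t=1+D_a(u^\delta_t)$.

\step{Step 1.} We claim that $\cR_\delta(f^\delta_t)\le\varrho_\delta K_t$ on $I$, where
\begin{equation}\label{rho}
\limsup_{\delta\to0}\varrho_\delta\le C_\lambda\,\bar q^{\,1-\nu/2}.
\end{equation}
Let $\delta\le r\le1$. Since $G_\delta$ gives a fixed positive mass to $\bar B(0,\delta)$,
\[
\iint_{|z|\le r}df^\delta_t\,df^\delta_t\le C\int u^\delta_t(\bar B(w,2r))\,f^\delta_t(dw)=C\int f^\delta_t(\bar B(v,2r))\,u^\delta_t(v)\,dv.
\]
By Proposition \ref{coer}(ii), and since $(\gamma+\nu)_-\le2$, this is at most $C_\lambda K_tr^\nu$. In the critical case, Proposition \ref{coer}(iii) provides the additional factor $(q(f_t,2r)+\delta)^{1-\nu/2}$. For $|z|\ge1/2$ we have $e_\delta(|z|)\le C\delta^{2-\nu}$, because $\gamma+\nu<2$. A dyadic decomposition thus gives
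\[
\cR_\delta(f^\delta_t)\le C_\lambda K_t\Big(\delta^{2-\nu}+\sum_{j\ge0,\ 2^j\delta\le1}2^{-j(2-\nu)}\,\varpi(2^j\delta)\Big).
\]
Here $\varpi(r)=\alpha(r)r^\nu$ in the noncritical cases. This function is bounded on $(0,1]$ and tends to $0$ as $r\to0$. In the critical case, $\varpi(r)=(\sup_Iq(f_t,2r)+\delta)^{1-\nu/2}$.

By weak continuity and tightness, $(t,r)\mapsto q(f_t,r)$ is upper semicontinuous on $I\times[0,\infty)$. Hence $\sup_Iq(f_t,r)\to\sup_Iq(f_t,0)$ as $r\to0$. In all cases, \eqref{rho} follows by dominated convergence in the sum.

\step{Step 2.} We prove (i). Take $\eta=1/4$ in \eqref{dH}, and choose $\e_\lambda$ so that \eqref{rho} implies $C_{1/4}\varrho_\delta\le1/4$ for $\delta$ small. Then $h(t)=H(u^\delta_t)$ satisfies, by Proposition \ref{coer}(i),
\[
h'\le-\tfrac12D_a(u^\delta_t)+1\le-c_\lambda e^{\nu h/4}+\tfrac32.
\]
The positive function $y=e^{-\nu h/4}$ thus satisfies $y'\ge\nu c_\lambda/4-3\nu y/8$. Whatever its initial value, $y(t)\ge c_\lambda\min(1,t-t_0)$. This is the announced bound for $u^\delta_t$, and we let $\delta\to0$ using the lower semicontinuity of $H$.

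\step{Step 3.} We prove (ii), and may assume that $H(f_{t_0})<\infty$. By Jensen's inequality, $H(u^\delta_{t_0})\le(1-\e)H(f_{t_0})+\e H(\mu)$. Since $\varrho_\delta\to0$, \eqref{dH} gives, as $\delta\to0$,
\[
H(u^\delta_{t_1})+(1-\eta-o(1))\int_{t_0}^{t_1}D_{\alpha^\delta}(u^\delta_t)\,dt\le H(f_{t_0})+o(1).
\]
Each $f_t$ has a density by (i), so that $u^\delta_t\to f_t$ a.e. We conclude by lower semicontinuity of $H$ and Fatou's lemma, and then let $\eta\to0$.
\end{proof}

\section{Conclusion}\label{scon}

\begin{prop}\label{global}
Let $\alpha$ be admissible, and let $(f_t)_{t\ge0}$ be a weak solution which does not start from a Dirac mass. Then \eqref{Hthm} holds. If $f_t\in\cS_\lambda$ for all $t\in[0,T]$, then for all $t\in(0,T]$ and all $r\in(0,1]$,
\begin{gather}
H(f_t)\le\frac4\nu\log_+\frac1t+C_\lambda,\label{Hl}\\
\int_0^T\sup_w\frac{f_\tau(\bar B(w,r))}{\jp w^{(\gamma+\nu)_-}}\,d\tau\le C_\lambda(1+T)\,r^\nu\log\frac2r.\label{conc}
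\end{gather}
\end{prop}

\begin{proof}
By Lemma \ref{spread}(ii), a suitable $\lambda$ exists for each $T$. In the noncritical cases, \eqref{Hl} and \eqref{Hthm} follow at once from Lemma \ref{local}. Steps 1 and 2 treat the critical case.

\step{Step 1.} We show that $f_t$ has no atom for a.e.\ $t$. Since $\gamma=-\nu$, we have $\delta^\nu e_\delta(r)\le\min(r/\delta,\delta/r)^{2-\nu}$. This is bounded by $1$ and tends to $0$ as $\delta\to0$, for every $r\ge0$, \emph{including} $r=0$. Recalling that $\e\le\delta$, we get $\delta^\nu\int_0^T\cR_\delta(f^\delta_t)dt\to0$ by dominated convergence. Moreover, $H(u^\delta_0)\le3\log(1/\delta)$ and $H(u_T^\delta)\ge-C_\lambda$. So \eqref{dH}, with $\eta=1/2$, implies that
\[
\delta^\nu\int_0^TD_a(u^\delta_t)\,dt\to0.
\]
But $q(f_t,0)\le Cq(u^\delta_t,\delta)\le C_\lambda\delta^\nu(1+D_a(u^\delta_t))$ by Proposition \ref{coer}(ii). Hence $\int_0^Tq(f_t,0)dt=0$.

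\step{Step 2.} The set $O=\{t\in[0,T]:q(f_t,0)<\e_\lambda\}$ is open in $[0,T]$ by upper semicontinuity, and has full measure by Step 1. Take $t_0\in O$ with $t_0<T$, and let $t_1=\sup\{t\le T:[t_0,t]\subset O\}>t_0$. By Lemma \ref{local}(i),
\[
H(f_t)\le\frac4\nu\log_+\frac1{t-t_0}+C_\lambda
\]
on $(t_0,t_1)$, and also at $t=t_1$ by lower semicontinuity. So $f_{t_1}$ has a density and $t_1\in O$, which forces $t_1=T$. Letting $t_0\to0$ in $O$, we get \eqref{Hl}.

In particular, $f_t$ has no atom if $t>0$, nor if $t=0$ when $H(f_0)<\infty$. Hence Lemma \ref{local}(ii) gives \eqref{Hthm}.

\step{Step 3.} The integrand in \eqref{conc} is bounded by $1$, which we use for $\tau\le r^\nu$. By Proposition \ref{coer}(ii), it is also bounded by $C_\lambda r^\nu(1+D(f_\tau))$. If $r^\nu<T$, then \eqref{Hthm} and \eqref{Hl} give $\int_{r^\nu}^TD(f_\tau)d\tau\le4\log(1/r)+C_\lambda$. This proves \eqref{conc}.
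\end{proof}

\begin{proof}[Proof of Theorem \ref{mr}(i)]
Let $\lambda,\phi_1,\phi_2$ be given by Lemma \ref{spread}(i). By \eqref{wbe} and \eqref{Abound}, $|\int\phi_i\,d(f_t-f_0)|\le C_{f_0}t$. So $f_t\in\cS_\lambda$ on an interval $[0,t_*]$ which does not depend on the solution. We get \eqref{Hbound} from \eqref{Hl} when $t\le t_*$, and from \eqref{Hthm} afterwards.
\end{proof}

We now assume that $-\nu<\gamma\le0$, and set $J(f)=\sup_w\int|v-w|^\gamma f(dv)$. We use the following result.

\begin{theorem}[{Fournier and Gu\'erin \cite[Lemma 1.1 and Theorem 1.3]{FG}}]\label{thFG}
Let $f$ and $\tilde f$ be two weak solutions which have densities at all times of $[t_0,t_1]$, and such that $J(f_t)+J(\tilde f_t)$ is integrable on $[t_0,t_1]$. Then
\[
W_2(f_{t_1},\tilde f_{t_1})\le W_2(f_{t_0},\tilde f_{t_0})\exp\Big(C\int_{t_0}^{t_1}\big[J(f_t)+J(\tilde f_t)\big]dt\Big).
\]
\end{theorem}

In \cite{FG}, $b$ is comparable to $\theta^{-1-\nu}$ on the whole of $(0,\pi]$. We reduce to this case by replacing $b$ by $b-c\ind_{(0,\pi/2]}+c\ind_{(\pi/2,\pi]}$ with $c$ small. This does not change $\cA$, because $\sigma\mapsto-\sigma$ exchanges $v'$ and $v'_*$.

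\begin{proof}[Proof of existence and uniqueness in Theorem \ref{mr}(ii)]
Existence follows from Lemma \ref{exist}. Next, $J(f)\le1+\sum_{j\ge0}2^{(j+1)|\gamma|}q(f,2^{-j})$. Since $|\gamma|<\nu$, \eqref{conc} shows that a weak solution which stays in $\cS_\lambda$ during $[0,T]$ satisfies
\begin{equation}\label{J}
\int_0^TJ(f_t)\,dt\le C_\lambda(1+T)\sum_{j\ge0}(j+1)2^{-j(\nu-|\gamma|)}\le C_\lambda(1+T).
\end{equation}
Let $f$ and $\tilde f$ be two weak solutions starting from $f_0$. They have densities at positive times, and they satisfy \eqref{J} for some $\lambda$. We apply Theorem \ref{thFG} on $[t_0,T]$ and let $t_0\to0$. The exponential stays bounded, while $W_2(f_{t_0},\tilde f_{t_0})\to0$ by Lemma \ref{spread}(ii). Hence $f_T=\tilde f_T$.
\end{proof}

\section{Besov regularity}

We keep the assumption $-\nu<\gamma\le0$. Let $I(f)=\int|\nabla f|^2/f$ be the Fisher information. Imbert, Silvestre and Villani proved that, in dimension $3$, $I$ is nonincreasing along smooth, positive and rapidly decaying solutions as soon as $r|\alpha'(r)|\le2\alpha(r)$ and $\int\theta^2b(\theta)d\theta<\infty$. This is \cite[Theorem 1.2]{ISV}, combined with the bound $\Lambda_b\ge1$ proved there; see also \cite[Lemma 2.1]{FMi}.

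\begin{lem}\label{fisher}
If $\tilde f_0$ is a positive probability density in the Schwartz class, the weak solution starting from $\tilde f_0$ satisfies $I(\tilde f_t)\le I(\tilde f_0)$ for all $t\ge0$.
\end{lem}

\begin{proof}
The collision operator associated with the bounded cross section $B_k$ is bounded on $L^1$ spaces with polynomial weights and commutes with translations. So the approximate solutions of Lemma \ref{exist} remain positive and in the Schwartz class. Since $|\gamma|\le2$, the above result applies to them. We conclude by Lemma \ref{exist}, uniqueness and the weak lower semicontinuity of $I$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{mr}(ii)]
Fix $t>0$ and $s=\nu/(2+|\gamma|)$. By \eqref{Hthm}, there is $t_0\in(0,t)$ such that $u=f_{t_0}$ satisfies $D(u)<\infty$. In this proof, the constants may depend on $u$ and $t$.

\step{Step 1.} We show that for all $h\in\rr^3$,
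\begin{equation}\label{sqrt}
\|\sqrt u(\cdot+h)-\sqrt u\|_{L^2}\le C|h|^s.
\end{equation}
By Lemma \ref{cyl}, and since $u$ is a density, there are three non-collinear points $v_1,v_2,v_3$ with $\cN(g_{v_i})<\infty$. Let $R$ be a linear rotation of angle $\vartheta$, and $R_iv=v_i+R(v-v_i)$. On the spherical harmonics of degree $l$, the operator $g\mapsto g\circ R-g$ has norm at most $\min(2,l\vartheta)$. As $a(|v-v_i|)\ge c\jp v^\gamma$, we deduce that
\[
\int\jp v^\gamma\big|\sqrt u(R_iv)-\sqrt u(v)\big|^2dv\le C\vartheta^\nu.
\]
Now $R_iR_1^{-1}$ is the translation by $({\rm Id}-R)(v_i-v_1)$. The map
\[
(R,S)\mapsto({\rm Id}-R)(v_2-v_1)+({\rm Id}-S)(v_3-v_1)
\]
is a submersion at $({\rm Id},{\rm Id})$, because $(v_2-v_1)^\perp+(v_3-v_1)^\perp=\rr^3$. So the translation by a small $h$ is a product of four such rotations, with angles at most $C|h|$. Each of them preserves the Lebesgue measure, and preserves $\jp v$ up to a constant factor. Therefore
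\[
\int\jp v^\gamma\big|\sqrt u(v+h)-\sqrt u(v)\big|^2dv\le C|h|^\nu.
\]
Cutting at $|v|=\rho\ge2$ and using the energy, we bound the square of the left-hand side of \eqref{sqrt} by $C(\rho^{|\gamma|}|h|^\nu+\rho^{-2})$. We choose $\rho=|h|^{-s}$. For $h$ not small, \eqref{sqrt} is obvious.

\step{Step 2.} For $\delta\in(0,1]$, we build a positive Schwartz density $\tilde u$, with entropy and energy bounded uniformly in $\delta$, such that
\begin{equation}\label{tilde}
I(\tilde u)\le C\delta^{2s-2},\qquad W_2(u,\tilde u)\le C\delta^{1+s}.
\end{equation}
Let $\bar u$ be the probability density proportional to $\chi(\cdot/\rho)^2u$, where $0\le\chi\le1$ is smooth, compactly supported and equal to $1$ near $0$. We take $\rho$ so large that $\bar u\le2u$ and $W_2(u,\bar u)\le\delta^2$. Then $\bar u$ satisfies \eqref{sqrt}, uniformly in $\rho$.

For $x>0$, put $n_x=G_x\star\sqrt{\bar u}$, so that $n_x^2\le G_x\star\bar u$. We have $\nabla(G_x\star\bar u)(v)=\int\nabla G_x(h)[\bar u(v-h)-n_x(v)^2]dh$. By the Cauchy--Schwarz inequality,
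\[
|\nabla(G_x\star\bar u)(v)|^2\le4(G_x\star\bar u)(v)\int\frac{|\nabla G_x(h)|^2}{G_x(h)}\big|\sqrt{\bar u}(v-h)-n_x(v)\big|^2dh.
\]
By \eqref{sqrt}, $\|\sqrt{\bar u}(\cdot-h)-n_x\|_{L^2}\le C(|h|+x)^s$. Hence $I(G_x\star\bar u)\le Cx^{2s-2}$. Since $\partial_xG_x=\frac x2\Delta G_x$, the Benamou--Brenier formula \cite[Chapter 8]{V03} gives
\[
W_2(\bar u,G_\delta\star\bar u)\le\int_0^\delta\frac x2\,I(G_x\star\bar u)^{1/2}dx\le C\delta^{1+s}.
\]
So $\tilde u=G_\delta\star\bar u$ has the required properties.

\step{Step 3.} Let $\tilde f$ be the weak solution equal to $\tilde u$ at time $t_0$. By \eqref{Hthm} and Lemma \ref{spread}(iii), it stays in a set $\cS_\lambda$ which does not depend on $\delta$. So \eqref{J}, Theorem \ref{thFG} and Lemma \ref{fisher} carry \eqref{tilde} to time $t$:
\[
I(\tilde f_t)\le C\delta^{2s-2},\qquad W_2(f_t,\tilde f_t)\le C\delta^{1+s}.
\]
Consequently, for all $\delta\in(0,1]$,
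\[
\|\nabla(G_\delta\star f_t)\|_{L^1}\le\|\nabla\tilde f_t\|_{L^1}+C\|D^2G_\delta\|_{L^1}W_2(f_t,\tilde f_t)\le C\delta^{s-1}.
\]
Writing $G_x=G_{x/\sqrt2}\star G_{x/\sqrt2}$, we deduce that $\|\Delta(G_x\star f_t)\|_{L^1}\le Cx^{s-2}$. Integrating in $x$ against $x/2$ gives $\|f_t-G_\delta\star f_t\|_{L^1}\le C\delta^s$. Finally $\|f_t(\cdot+h)-f_t\|_{L^1}\le C\delta^s+C|h|\delta^{s-1}$, and we take $\delta=|h|$.
\end{proof}

\section{Optimality}

\begin{proof}[Proof of Proposition \ref{opt}]
Let $d(v)=\min(|v-e|,|v+e|)$ and $\nu_0=\min(\nu,\gamma+\nu)\ge0$. Throughout, $t\le1/2$. We denote by $\chi$ a smooth function, on $\rr^3$ or on $\rr$, supported in the unit ball and such that $0\le\chi\le1=\chi(0)$.

\step{Step 1.} For $x\in(0,1]$, let $\phi_x(v)=1-\chi((v-e)/x)-\chi((v+e)/x)$. It is nonnegative, vanishes at $\pm e$ and equals $1$ on $\{d\ge x\}$. Lemma \ref{taylor}, with $L=(|z|/2x)\,{\rm Id}$, gives $|\cA\phi_x|\le C|z|^{\gamma+\nu}x^{-\nu}$. Hence
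\begin{equation}\label{far}
f_t(d\ge x)\le Ctx^{-\nu}.
\end{equation}
Using the test function $\jp v^2(1-\phi_{1/2})$ and the conservation of energy, we also get $\int_{\{d\ge1/2\}}\jp v^2df_t\le Ct$. It follows that $\Theta=\min(d,1)^{\nu_0}+\jp v^2\ind_{\{d\ge1/2\}}$, with the convention $0^0=1$, satisfies
\[
\int\Theta\,df_t\le Ct^{\nu_0/\nu}\log(1/t).
\]

\step{Step 2.} For $y\in(0,1/2]$, let $\psi_y(v)=1-\chi((|v|^2-1)/y)$. Since $|D^2\psi_y|\le Cy^{-2}$, we have $|\cA\psi_y|\le C|z|^{\gamma+\nu}y^{-\nu}$ as above. On the other hand, $|v'|^2$ and $|v_*'|^2$ are equal to $(|p|^2+|z|^2)/4\pm|z|\,p\cdot\sigma/2$. So we may also apply Lemma \ref{taylor} with $L\sigma=|z|\,p\cdot\sigma/(2y)$. Altogether,
\[
|\cA\psi_y|\le Cy^{-\nu}|z|^{\gamma+\nu}\min(1,|p|)^\nu\le Cy^{-\nu}\big(\Theta(v)+\Theta(v_*)\big).
\]
For the last inequality, note that if $d(v)$ and $d(v_*)$ are both less than $1/2$, then $|z|\le3$ and one of $|z|$, $|p|$ is at most $d(v)+d(v_*)$. Otherwise, use that $\gamma+\nu\le2$. By Step 1,
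\begin{equation}\label{shell}
f_t\big(\big||v|^2-1\big|\ge y\big)\le Cy^{-\nu}t^{1+\nu_0/\nu}\log(1/t).
\end{equation}

\step{Step 3.} Fix $\eta\in(0,1/\nu)$, and take $x=t^{1/\nu-\eta}$ and $y=t^{1/\nu+\nu_0/\nu^2-\eta}$. The set $A_t=\{d<x,\ ||v|^2-1|<y\}$ has volume $|A_t|\le Cx^2y$. By \eqref{far} and \eqref{shell}, $f_t(A_t)\to1$ as $t\to0$. The relative entropy of $f_t$ with respect to $(\ind_{A_t}/|A_t|+G_1)/2$ is nonnegative, so that
\[
H(f_t)\ge f_t(A_t)\log(1/|A_t|)-C.
\]
Hence $\liminf H(f_t)/\log(1/t)\ge3/\nu+\nu_0/\nu^2-3\eta$, and we let $\eta\to0$.
\end{proof}

\section{Existence for very soft potentials}

\begin{proof}[Proof of Theorem \ref{mr}(iii)]
We assume that $-2<\gamma+\nu<0$, and the constants may depend on $f_0$. For $\kappa\in(0,1]$, Lemma \ref{exist} provides a weak solution $f^\kappa$ starting from $f_0$, for the admissible kernel $\alpha(r)=(r^2+\kappa^2)^{\gamma/2}$. We denote by $\cA_\kappa$ the corresponding operator. Recall that the constants in Proposition \ref{global} do not depend on $\kappa$.

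\step{Step 1.} Suppose that $f^\kappa_t\in\cS_\lambda$ on $[0,T]$. We integrate $f_t^\kappa(\bar B(w,r))$ against $f^\kappa_t(dw)$, and use \eqref{conc} and $(\gamma+\nu)_-\le2$. This gives $\int_0^T\iint_{|z|\le r}df^\kappa_t\,df^\kappa_t\,dt\le C_{\lambda,T}\,r^\nu\log(2/r)$. Since $\gamma+\nu+2>0$, a dyadic summation yields, for $r\in(0,1]$,
\begin{equation}\label{diag}
\int_0^T\iint_{0<|z|<r}|z|^{\gamma+2}\,df^\kappa_t\,df^\kappa_t\,dt\le C_{\lambda,T}\,\varpi(r),\qquad\varpi(r):=r^{\gamma+\nu+2}\log\frac2r.
\end{equation}
For $\phi\in C_b^2$, \eqref{Abound} gives $|\cA_\kappa\phi|\le C_\phi|z|^{\gamma+2}$ everywhere, and $|\cA_\kappa\phi|\le C_\phi r^{-2}$ when $|z|\ge r$. So for $t,t'\in[0,T]$,
\begin{equation}\label{equi}
\Big|\int\phi\,d(f^\kappa_t-f^\kappa_{t'})\Big|\le C_{\phi,\lambda,T}\big(\varpi(r)+|t-t'|r^{-2}\big).
\end{equation}
These constants can be taken nondecreasing in $T$.

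\step{Step 2.} Let $\lambda,\phi_1,\phi_2$ be given by Lemma \ref{spread}(i), and let
\[
T_\kappa=1\wedge\inf\Big\{t\ge0:\ \min_i\int\phi_i\,df^\kappa_t\le\lambda\Big\}.
\]
Then $f^\kappa_t\in\cS_\lambda$ on $[0,T_\kappa]$. If $T_\kappa<1$, \eqref{equi} shows that $\lambda\le C(\varpi(r)+T_\kappa r^{-2})$. Choosing $r$ small, we find $t_*>0$ such that $T_\kappa\ge t_*$ for all $\kappa$. By \eqref{Hl} and \eqref{Hthm}, the solutions $f^\kappa$ satisfy \eqref{Hbound}, uniformly in $\kappa$. By Lemma \ref{spread}(iii), they then stay in a single set $\cS_{\lambda'}$ at all times. So \eqref{diag} and \eqref{equi} hold for every $T$, uniformly in $\kappa$.

\step{Step 3.} By tightness and \eqref{equi}, there is a sequence $\kappa\to0$ along which $f^\kappa_t$ converges weakly to some $f_t$, for all $t\ge0$. By lower semicontinuity, $(f_t)_{t\ge0}$ satisfies \eqref{Hbound}, \eqref{diag} and $m_2(f_t)\le m_2(f_0)$.

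Let $\phi\in C^2_b$. On $\{|z|\ge r/2\}$, the functions $\cA_\kappa\phi$ are continuous and bounded, and they tend uniformly to $\cA\phi$. By \eqref{diag}, the region $\{|z|<r\}$ contributes at most $C_{\phi,T}\,\varpi(r)$ to the weak formulation, for $f^\kappa$ as well as for $f$. Letting $\kappa\to0$ and then $r\to0$, we obtain \eqref{wbe}.

The momentum is conserved because the energy is bounded. The energy is conserved by the last argument in the proof of Lemma \ref{exist}, since $|z|^{\gamma+2}$ is integrable by \eqref{diag}. Thus $(f_t)_{t\ge0}$ is a weak solution.
\end{proof}

\end{document}
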